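\documentclass[11pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm, setspace}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{restatePoly}{Theorem~\ref{thm:polynomial}}
\newtheorem*{restateGen}{Theorem~\ref{thm:general}}
\newtheorem*{restateCirc}{Theorem~\ref{thm:circuits}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{Property~(T) for polynomial automorphisms, and random reversible circuits}
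\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\onehalfspace

\begin{abstract}
We show that the elementary automorphisms of degree at most two of $\Z[x_1,\dots,x_n]$ generate a group with Kazhdan's property~(T) for all $n\geq 11$. The same holds over every finitely generated commutative ring and for free associative and free Lie algebras, with no restriction on small primes. The proof bounds the curvature of cocycles that vanish on $\SL(n,\Z)$. As an application, we show that random reversible circuits on $N$ bits have a spectral gap of the optimal order $1/N$, uniformly over all representations and even for nearest-neighbor gates.
\end{abstract}

\maketitle

\section{Introduction}

Many of the known groups with Kazhdan's property~(T) are generated by elementary matrices (see \cite{BHV} for background). The classical example is $\SL(n,\Z)$, $n\geq 3$. After work of Shalom, Vaserstein and Kassabov, it was proved by Ershov and Jaikin-Zapirain \cite{EJ} that $\EL_n(R)$, $n\geq 3$, has property~(T) for every finitely generated unital ring $R$.

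An elementary matrix adds to one coordinate a linear function of the others. If polynomial functions are allowed, one obtains the \emph{elementary automorphisms} $x_i\mapsto x_i+p$ of $R[x_1,\dots,x_n]$, where $p$ does not involve $x_i$ and the other variables stay fixed. Together with the linear maps they generate the tame automorphism group, and one would like to know whether property~(T) survives the passage to these nonlinear groups.

So far this was known under arithmetic restrictions. Caprace and Kassabov \cite{CK} proved property~(T) for groups generated by maps $x_i\mapsto x_i+ax_{i+1}^{e_i}$, for instance over $\F_p$ with $p>4\max e_i$. Bartholdi and Kassabov \cite{BK} treated free algebras over an operad with operations of arity at most $r$, provided that the primes up to $3+r+4\sqrt{r-1}$ are inverted. Both proofs need certain fixed spaces to be nearly orthogonal, which fails at small primes. To our knowledge, the integral case and the case of characteristic two have remained open. We settle them from rank $11$ on.

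\begin{restatePoly}
Let $R$ be a finitely generated commutative unital ring and $n\geq 11$. Let $F_n$ be the polynomial ring, the free associative algebra or the free Lie algebra over $R$ on $x_1,\dots,x_n$. The subgroup of $\Aut_R(F_n)$ generated by the elementary automorphisms of degree at most two has property~(T). It contains all elementary automorphisms of $F_{n-1}$, of any degree.
\end{restatePoly}

The proof uses nothing about the product except that it is additive in each argument. Let $A$ be an abelian group with a finite family of \emph{operations} $f\colon A^k\to A$, $0\leq k\leq r$, that are additive in each variable. We write $t_i(\tau)$ for the map of $A^n$ that replaces $x_i$ by $x_i+\tau(x)$. Let $\Gamma_n(A)$ be the group generated by all
\[
t_i(x_j)\quad\text{and}\quad t_i\big(f(x_{j_1},\dots,x_{j_k})\big),\qquad i\notin\{j,j_1,\dots,j_k\}.
\]

\begin{restateGen}
If $r\geq 1$ and $n\geq 4r+3$, then $\Gamma_n(A)$ has property~(T).
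\end{restateGen}

Our starting point is Nitsche's geometric reading \cite{N} of Ozawa's inequality $\Delta^2\geq\eps\Delta$ \cite{O}. In this reading one has to bound the curvature of cocycles from below, and the task is simplified by the fact that a harmonic cocycle vanishes on every finite subgroup that normalizes the generating set. We let the infinite Kazhdan subgroup $\SL(n,\Z)$ play the part of this finite subgroup. With so much symmetry, the curvature can be read off from a single inner product, up to an error that is exponentially small in $n$. We bound this inner product from below by the parallelogram identity for commuting subgroups, the source of positivity in \cite[Lemma~3.6]{KKN} and \cite[Section~4.1]{N}.

Computer-free arguments in the spirit of \cite{N} were given for $\Aut$ of free groups in \cite{N2}, and for a wider class of groups by Sauer and Schesler \cite{SS}. They pass to the limit $n\to\infty$ and concern generators that involve two coordinates. Our generators involve $r+1$ coordinates, and our estimates are made in a fixed rank. We also borrow the use of spectral measures of abelian subgroups from Burger and Shalom \cite{Sh}.

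\medskip

For $A=\F_2$ the generators of $\Gamma_N(A)$ are the NOT, CNOT and Toffoli gates on $N$ bits. The random walk on $\Alt(\{0,1\}^N)$ that applies a random gate to three bits was introduced by Gowers \cite{G} as a source of almost $t$-wise independent permutations. Its spectral gap on $t$-tuples has since been estimated in, among others, \cite{HMMR,BH,GHKO}. The strongest bounds that we know of are due to Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHH}. They obtain $\Omega(N^{-3})$ for all $t$, and $N^{-1}/\mathrm{polylog}(N,t)$ for $t\leq 2^{\alpha N}$ with a fixed $\alpha<1$. Since our curvature bound does not depend on the rank, it gives the sharp order for all $t$.

\begin{restateCirc}
There is $c>0$ such that the following holds for all $N\geq 4$ and every unitary representation of $\Alt(\{0,1\}^N)$ without non-zero invariant vectors. If $1-Q_j$ is the average over all gates on the bits $j,j+1,j+2$, then $\sum_{j=1}^{N-2}Q_j\geq c$.
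\end{restateCirc}

It follows that the gap is $\Theta(1/N)$, both for arbitrary and for consecutive triples of bits, and that brickwork circuits have a constant gap (Corollary~\ref{cor:walks}).

\section{The cocycle perspective relative to a subgroup}

\subsection{Preliminaries on fixed vectors and spectral measures}
Let $\pi$ be a unitary representation of a group $\Gamma$ on a complex Hilbert space $\Hi$. For $K<\Gamma$ we denote by $P_K$ the orthogonal projection onto the space $\Hi^K$ of $K$-fixed vectors, and we put $Q_K=1-P_K$. If $g$ normalizes $K$, then $\pi(g)$ commutes with $P_K$. In particular, commuting subgroups have commuting projections.

If $V<\Gamma$ is countable and abelian, every $\xi\in\Hi$ has a spectral measure $\mu_\xi$ of mass $\|\xi\|^2$ on the dual group $\widehat V$. For $V_0<V$, the number $\|P_{V_0}\xi\|^2$ is the measure of the set of characters that are trivial on $V_0$. If $g$ normalizes $V$ and fixes $\xi$, then $\mu_\xi$ is invariant under the automorphism of $\widehat V$ induced by $g$.

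\begin{lemma}\label{lem:spread}
Let $T$ be a countable abelian group, $I\subsetneq L$ finite sets, and $V\cong T^L$ a subgroup of $\Gamma$. Let $\xi\in\Hi$ satisfy $P_V\xi=0$. Assume that each elementary operation $\tau_i\mapsto\tau_i+\tau_j$ on $T^L$, $i\neq j$, is induced by conjugation with an element that fixes $\xi$. Then
\[
\|P_{T^I}\xi\|^2\leq 2^{-|I|}\,\|\xi\|^2 .
\]
\end{lemma}

\begin{proof}
We write $\widehat V=\widehat T^L$ additively. The measure $\mu_\xi$ has no atom at $0$ and is invariant under all operations $\chi_i\mapsto\chi_i+\chi_j$. Order the set $L\setminus I$. Let $Y_j$ consist of those $\chi$ that vanish on all coordinates in $I$ and for which $j$ is the first index in $L\setminus I$ with $\chi_j\neq0$. Then $\|P_{T^I}\xi\|^2=\sum_j\mu_\xi(Y_j)$.

For $B\subset I$ let $Y_{j,B}$ be the image of $Y_j$ under the map that adds $\chi_j$ to all coordinates in $B$. It has the same measure as $Y_j$. The sets $Y_{j,B}$ are pairwise disjoint, because $j$ can be read off from the coordinates outside $I$, and $B$ is the set of non-zero coordinates in $I$. Hence $2^{|I|}\sum_j\mu_\xi(Y_j)\leq\|\xi\|^2$.
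\end{proof}

\subsection{Proving a spectral gap with curvature}
Assume that $\Gamma$ is generated by two subgroups $H$ and $U$. A vector $v\in\Hi^H$ defines a cocycle $\gamma\mapsto\pi(\gamma)v-v$ that vanishes on $H$. We measure its size by $\|Q_Uv\|^2$, the squared distance from $v$ to the $U$-fixed vectors. As a function on $\Hi^H$, this quantity has gradient $2P_HQ_Uv$. Following the terminology of \cite{N}, we call $\|P_HQ_Uv\|^2$ the \emph{curvature} of the cocycle. A sequence of cocycles of size one and vanishing curvature is what gives rise to a harmonic cocycle in the limit. Excluding such sequences amounts to Ozawa's inequality for the operator $P_HQ_UP_H$.

\begin{lemma}\label{lem:criterion}
Let $\kappa>0$, and assume that $\|P_HQ_Uv\|^2\geq\kappa\|Q_Uv\|^2$ for all $v\in\Hi^H$. Then $\|Q_Uv\|^2\geq\kappa\|v\|^2$ for all $v\in\Hi^H$ orthogonal to $\Hi^\Gamma$.
\end{lemma}

\begin{proof}
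The operator $\Delta=P_HQ_U$ on $\Hi^H$ is positive, with $\langle\Delta v,v\rangle=\|Q_Uv\|^2$. Its kernel is $\Hi^H\cap\Hi^U=\Hi^\Gamma$. The assumption reads $\Delta^2\geq\kappa\Delta$, so the spectrum of $\Delta$ avoids the interval $(0,\kappa)$.
\end{proof}

\section{The curvature bound}

\subsection{The setting}\label{sec:setting}
Let $r\geq1$, $n\geq 4r+3$ and $\Gamma=\Gamma_n(A)$. Let $H<\Gamma$ be the image of $\SL(n,\Z)$, which is generated by the maps $t_i(x_j)$.

For $J\subset\{1,\dots,n\}$ let $T(J)$ be the additive group of functions $A^n\to A$ generated by the finitely many functions $f(x_{j_1},\dots,x_{j_k})$, where $f$ is an operation and $j_1,\dots,j_k\in J$. Since the operations are additive in each variable, $T(J)$ is stable under integral linear substitutions of the variables in $J$. If $I$ is disjoint from $J$, we put
\[
U(I,J)=\big\langle t_i(\tau)\ \big|\ i\in I,\ \tau\in T(J)\big\rangle\cong T(J)^I,\qquad U_J=U(J^c,J).
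\]
These groups are abelian, because their elements change only the coordinates in $I$, by amounts that depend only on the coordinates in $J$.

For $L\subset\{1,\dots,n\}$ let $\SL_L<\SL(n,\Z)$ be the block subgroup on the coordinates in $L$. Let $H_J<\SL(n,\Z)$ be the group of matrices whose rows with index in $J$ are those of the identity matrix. We use the same names for the images in $H$.

From now on we fix a partition
\[
\{1,\dots,n\}=I\sqcup J\sqcup J',\qquad |J|=|J'|=r,\qquad \eps=2^{-|I|}\leq 2^{-2r-3}.
\]
For $h\in\SL(n,\Z)$, the conjugate $h\,t_i(\tau)\,h^{-1}$ is the map $x\mapsto x+(he_i)\,\tau(h^{-1}x)$. This formula has three consequences.

\begin{enumerate}
\item[(a)] Signed permutation matrices permute the groups $U(\cdot,\cdot)$ according to the underlying permutation. Hence $\Gamma=\langle H,U_J\rangle$, and some $\sigma\in H$ conjugates $U_J$ to $U_{J'}$.
\item[(b)] The group $H_J$ normalizes $U_J$, and its subgroup $\SL_{J^c}$ induces all elementary operations on $U_J\cong T(J)^{J^c}$. The same holds for $J'$.
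\item[(c)] Let $S<H$ be the abelian group generated by the $t_{j'}(x_j)$ with $j\in J$, $j'\in J'$. Then $s^{-1}t_i(\tau)s=t_i(\tau\circ s)$ for $s\in S$, $i\in I$ and $\tau\in T(J\cup J')$. So $S$ normalizes $U(I,J\cup J')$ and centralizes $U(I,J)$.
\end{enumerate}

We will compare the vectors $Q_{U_J}v$ and $Q_{U_{J'}}v$ for $v\in\Hi^H$. Their inner product is bounded from above in Section~\ref{sec:symmetry} and from below in Section~\ref{sec:parallelogram}.

\subsection{A bound from the linear symmetry}\label{sec:symmetry}
This subsection concerns only unitary representations of $\SL(n,\Z)$. For $L\subset J^c$ we define the row group and the column group
\[
R_J(L)=\langle t_j(x_l)\mid j\in J,\ l\in L\rangle,\qquad C_J(L)=\langle t_l(x_j)\mid j\in J,\ l\in L\rangle
\]
inside $\SL(n,\Z)$. Both are isomorphic to $(\Z^J)^L$, and $\SL_L$ induces all elementary operations on them. We have $H_J=C_J(J^c)\rtimes\SL_{J^c}$. Together, $H_J$ and $R_J(J^c)$ generate $\SL(n,\Z)$.

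The next proof plays a row group against the opposite column group, as Mimura does in \cite{M}, and it uses Heisenberg subgroups in the manner of \cite{EJ}.

\begin{lemma}\label{lem:row}
If $\xi$ is fixed by $H_J$ and $P_H\xi=0$, then $\|P_{R_J(I)}\xi\|^2\leq 3\eps\|\xi\|^2$.
\end{lemma}

\begin{proof}
Put $L=J^c$, $R=R_J(L)$, $C=C_J(L)$ and $\delta=2^{2-|L|}$. Since $|L|=|I|+r$, we have $\delta\leq2\eps<1$. The projections $P_R$ and $P_C$ commute with $\SL_L$. Hence $X=P_CP_R$ restricts to a positive contraction of $\Hi^{H_J}$, and the vectors fixed by $X$ are those in $\Hi^H$.

Let $\xi\in\Hi^{H_J}$ be arbitrary for the moment, and put $\rho=P_R\xi$. Choose $i\in L$ and let $L'=L\setminus\{i\}$. The commutators of $R_J(L')$ with $C_J(\{i\})$ lie in
\[
Z=\langle t_i(x_l)\mid l\in L'\rangle<\SL_L,
\]
and $Z$ commutes with both groups. Thus the two groups preserve $\Hi^Z$ and commute on it. As $\xi$ lies in $\Hi^Z$ and is fixed by $C_J(\{i\})$, the vector $\xi_1=P_{R_J(L')}\xi$ is fixed by $C_J(\{i\})$, too.

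We apply Lemma~\ref{lem:spread} to the group $R$ and the $\SL_L$-fixed vector $\xi-\rho$. This gives
\[
\|\xi_1-\rho\|^2\leq 2^{1-|L|}\|\xi-\rho\|^2 .
\]
We apply it again, to the group $C$ and the $\SL_L$-fixed vector $Q_C\rho$, and obtain
\[
\|Q_C\rho\|^2\leq2\|Q_{C_J(\{i\})}\rho\|^2=2\|Q_{C_J(\{i\})}(\rho-\xi_1)\|^2\leq\delta\|\xi-\rho\|^2 .
\]
The left side equals $\langle(X-X^2)\xi,\xi\rangle$ and the right side equals $\delta\langle(1-X)\xi,\xi\rangle$. Therefore $(1-X)(\delta-X)\geq0$, and the spectrum of $X$ lies in $[0,\delta]\cup\{1\}$.

Now assume $P_H\xi=0$. Then $\|\rho\|^2=\langle X\xi,\xi\rangle\leq\delta\|\xi\|^2$. A third application of Lemma~\ref{lem:spread}, to $R$ and $\xi-\rho$, yields
\[
\|P_{R_J(I)}\xi\|^2=\|\rho\|^2+\|P_{R_J(I)}(\xi-\rho)\|^2\leq(\delta+\eps)\|\xi\|^2.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:decorrelation}
Let $\xi$ be fixed by $H_J$, let $\xi'$ be fixed by $H_{J'}$, and assume $P_H\xi=P_H\xi'=0$. Then $|\langle\xi,\xi'\rangle|\leq3\eps\|\xi\|\|\xi'\|$.
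\end{corollary}

\begin{proof}
The groups $R_J(I)<H_{J'}$ and $R_{J'}(I)<H_J$ commute. Hence
\[
\langle\xi,\xi'\rangle=\langle P_{R_{J'}(I)}\xi,P_{R_J(I)}\xi'\rangle=\langle P_{R_J(I)}\xi,P_{R_{J'}(I)}\xi'\rangle .
\]
Now use Lemma~\ref{lem:row} for $J$ and for $J'$.
\end{proof}

\subsection{A bound from the parallelogram identity}\label{sec:parallelogram}
Write $Q=Q_{U(I,J)}$ and $Q'=Q_{U(I,J')}$. Both groups lie in the abelian group $V=U(I,J\cup J')$, so $Q$ and $Q'$ commute. Geometrically, the points $v$, $v-Qv$, $v-Q'v$ and $(1-Q)(1-Q')v$ form a quadrilateral, and
\begin{equation}\label{eqn:parallelogram}
\langle Qv,Q'v\rangle=\|Q'Qv\|^2
\end{equation}
measures how far it is from being a parallelogram. We show that it is always far from being one.

\begin{lemma}\label{lem:overlap}
Every $v\in\Hi^H$ satisfies $\|Q'Qv\|^2\geq2^{-r}\|Qv\|^2$.
\end{lemma}

\begin{proof}
Let $\mu$ be the spectral measure of $Qv$ on $\widehat V$. By (c), the group $S$ fixes $Qv$, so $\mu$ is $S$-invariant. Let $D\subset\widehat V$ be the set of characters that are non-trivial on $U(I,J')$. Then $\|Q'Qv\|^2=\mu(D)$.

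Order the finitely many generators $t_i(f(x_{j_1},\dots,x_{j_k}))$ of $U(I,J)$. Almost every character is non-trivial on one of them, and we partition these characters according to the first such generator. Since $S$ centralizes $U(I,J)$, each part is $S$-invariant. It suffices to show $\mu(Y\cap D)\geq2^{-r}\mu(Y)$ for the part $Y$ that belongs to a generator $t_i(\tau)$, $\tau=f(x_{j_1},\dots,x_{j_k})$.

As $k\leq r$, we can choose distinct indices $j'_1,\dots,j'_k\in J'$. Put
\[
\tau'=f(x_{j'_1},\dots,x_{j'_k}),\qquad s_B=\prod_{l\in B}t_{j'_l}(x_{j_l})\in S\quad\text{for }B\subset\{1,\dots,k\}.
\]
Additivity in each variable gives
\[
\tau=\sum_B(-1)^{k-|B|}\,\tau'\circ s_B .
\]
So every $\chi\in Y$ is non-trivial on one of the elements $t_i(\tau'\circ s_B)=s_B^{-1}t_i(\tau')s_B$. Since $t_i(\tau')\in U(I,J')$, the set $Y$ is covered by $2^k$ translates of $Y\cap D$ under $S$. The claim follows.
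\end{proof}

\subsection{Combining the bounds}

\begin{theorem}\label{thm:gap}
In every unitary representation of $\Gamma_n(A)$, $n\geq4r+3$, all $v\in\Hi^H$ satisfy
\[
\|P_HQ_{U_J}v\|^2\geq2^{-r-4}\,\|Q_{U_J}v\|^2 .
\]
If $v$ is also orthogonal to $\Hi^\Gamma$, then for every $i\notin J$
\[
\|Q_{U_J}v\|^2\geq2^{-r-4}\|v\|^2\qquad\text{and}\qquad\|Q_{U(\{i\},J)}v\|^2\geq2^{-r-5}\|v\|^2 .
\]
\end{theorem}

\begin{proof}
Let $\eta=Q_{U_J}v$ and $\eta'=Q_{U_{J'}}v$. By (a) we have $\eta'=\pi(\sigma)\eta$, so $\|\eta'\|=\|\eta\|$ and $P_H\eta'=P_H\eta$. By (b), $\eta$ is fixed by $H_J$ and $\eta'$ is fixed by $H_{J'}$. Corollary~\ref{cor:decorrelation}, applied to $Q_H\eta$ and $Q_H\eta'$, shows
\begin{equation}\label{eqn:upper}
\operatorname{Re}\langle\eta,\eta'\rangle\leq\|P_H\eta\|^2+3\eps\|\eta\|^2 .
\end{equation}

Since $U(I,J)<U_J$, we have $Q\eta=Qv$. Thus $\eta=Qv+\zeta$ with $\zeta=P_{U(I,J)}\eta$, and likewise $\eta'=Q'v+\zeta'$. By (b) and Lemma~\ref{lem:spread}, both $\|\zeta\|^2$ and $\|\zeta'\|^2$ are at most $\eps\|\eta\|^2$. In particular, $(1-\eps)\|\eta\|^2\leq\|Qv\|^2\leq\|\eta\|^2$. We expand
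\[
\langle\eta,\eta'\rangle=\langle Qv,Q'v\rangle+\langle\zeta,\eta'\rangle+\langle Qv,\zeta'\rangle
\]
and use Equation~\ref{eqn:parallelogram} and Lemma~\ref{lem:overlap} to get
\begin{equation}\label{eqn:lower}
\operatorname{Re}\langle\eta,\eta'\rangle\geq\big(2^{-r}(1-\eps)-2\sqrt\eps\,\big)\|\eta\|^2 .
\end{equation}
As $\eps\leq2^{-2r-3}$ and $r\geq1$, we have
\[
2^{-r}(1-\eps)-2\sqrt\eps-3\eps\ \geq\ 2^{-r}\Big(1-\frac1{\sqrt2}-\frac7{32}\Big)\ >\ 2^{-r-4}.
\]
So Equations~\ref{eqn:upper} and~\ref{eqn:lower} give the first inequality. The second follows from Lemma~\ref{lem:criterion}. For the third, Lemma~\ref{lem:spread} shows $\|Q_{U(\{i\},J)}v\|^2=\|Q_{U(\{i\},J)}\eta\|^2\geq\frac12\|\eta\|^2$.
\end{proof}

\begin{theorem}\label{thm:general}
If $r\geq 1$ and $n\geq 4r+3$, then $\Gamma_n(A)$ has property~(T).
\end{theorem}

\begin{proof}
We use two classical facts \cite[Section~4.2]{BHV}: the group $\SL(n,\Z)$ has property~(T), and the pair $(\SL(2,\Z)\ltimes\Z^2,\Z^2)$ has relative property~(T).

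Suppose that a representation of $\Gamma$ has almost invariant unit vectors $(v_m)$, but $\Hi^\Gamma=0$. The first fact gives $\|Q_Hv_m\|\to0$. After projecting and normalizing, we may assume $v_m\in\Hi^H$.

Let $t=t_i(\tau)$ be one of the finitely many generators of $U_J$, and choose $i'\in J^c\setminus\{i\}$. The elements $t_i(\tau),t_{i'}(\tau)$ and the group $\SL_{\{i,i'\}}$ generate a quotient of $\SL(2,\Z)\ltimes\Z^2$. The orthogonal complement of the $\Z^2$-fixed vectors is a subrepresentation of this group, and by the second fact it has no almost invariant vectors. Hence $\|Q_{\langle t\rangle}v_m\|\to0$. The projections $Q_{\langle t\rangle}$ commute, so $Q_{U_J}\leq\sum_tQ_{\langle t\rangle}$ and $\|Q_{U_J}v_m\|\to0$. This contradicts Theorem~\ref{thm:gap}.
\end{proof}

\begin{remark}
The theorem fails in every rank for operations that are not additive. Take $A=\Z\oplus\F_2[\Z]$ and $f(m,b)=(0,\delta_m)$. Each element of $\Gamma_n(A)$, $n\geq3$, can be written uniquely as
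\[
x\mapsto hx+\sum_wu_w\,f(w(x)),
\]
where $h\in\SL(n,\Z)$, the index $w$ runs through the primitive integral linear forms, and the $u_w\in\F_2^n$ are almost all zero. The group therefore acts on the set of pairs $(w,u)$ and commensurates the subset $\{u=0\}$. The number of non-zero $u_w$ is unbounded, which rules out property~(T).
\end{remark}

\section{Application to polynomial automorphisms}

Let $R$ be a commutative unital ring with generators $a_1,\dots,a_m$. Let $F_n$ be the polynomial ring, the free unital associative algebra or the free Lie algebra over $R$ on $x_1,\dots,x_n$. We regard $F_{n-1}$ as a subalgebra and extend its automorphisms by fixing $x_n$.

\begin{theorem}\label{thm:polynomial}
Let $n\geq11$. The subgroup of $\Aut_R(F_n)$ generated by the elementary automorphisms of degree at most two has property~(T). It contains all elementary automorphisms of $F_{n-1}$, of any degree.
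\end{theorem}

\begin{proof}
Take $A=F_n$. As operations we use the product (or bracket), the multiplications by $a_1,\dots,a_m$ and, except in the Lie case, the constant $1$. Then $r=2$, and $\Gamma_n(A)$ has property~(T) by Theorem~\ref{thm:general}.

The group $\Aut_R(F_n)$ acts on $A^n=\operatorname{Hom}_R(F_n,F_n)$ by precomposition with the inverse. The action is faithful, as one sees from the orbit of the identity. The elementary automorphism $x_i\mapsto x_i+p$ acts as $t_i(-p)$. So $\Gamma_n(A)$ is a subgroup of $\Aut_R(F_n)$, generated by certain elementary automorphisms of degree at most two.

We claim that $t_i(p)\in\Gamma_n(A)$ whenever $p$ involves neither $x_i$ nor $x_l$, for some $l\neq i$. This implies both statements, since a monomial of degree at most two omits all but two variables.

By additivity it suffices to treat the elements $p$ that arise from $1$ or from a variable by repeated left multiplication with variables and with the scalars $a_s$. These span the free algebra additively in all three cases. We use induction on the number of multiplications, for all pairs $(i,l)$ at once. At the start, $t_i(p)$ is a generator. For the inductive step, let $q$ be $x_jx_l$ with $j\notin\{i,l\}$, or $a_sx_l$. Then $t_i(q)$ is a generator, and $t_l(p)\in\Gamma_n(A)$ by induction. The element
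\[
t_l(p)^{-1}\,t_i(q)\,t_l(p)\,t_i(q)^{-1}
\]
equals $t_i(x_jp)$, respectively $t_i(a_sp)$. This proves the claim.
\end{proof}

For $n=2$ and $R\neq0$ the statement is false for polynomial rings. Over a residue field $k$ of $R$, the group contains the H\'enon map $(x,y)\mapsto(y,y^2-x)$, which acts hyperbolically on the tree of the Jung--van der Kulk decomposition of $\Aut_k(k[x,y])$. Our estimates do not decide the ranks in between.

\begin{question}
What is the least $n$ for which the elementary automorphisms of degree at most two of $\Z[x_1,\dots,x_n]$ generate a group with property~(T)? It lies between $3$ and $11$.
\end{question}

\section{Application to random reversible circuits}

Let $N\geq4$ and $G=\Alt(\{0,1\}^N)$. A \emph{gate} on a set of three bits is a permutation of $\{0,1\}^3$, applied to these bits. Gates are even permutations of $\{0,1\}^N$. Let $G_j<G$ be the group of gates on the bits $j,j+1,j+2$, and let $Q_j=Q_{G_j}$.

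We take $A=\F_2$, with the product and the constant $1$ as operations. Then $H=\SL(N,\F_2)$, and $\Gamma_N(A)=G$, because every even permutation is a product of NOT, CNOT and Toffoli gates \cite{SPMH}. For $N\geq11$, Theorem~\ref{thm:gap} says that
\begin{equation}\label{eqn:one-gate}
\|Q_1v\|^2\geq\|Q_{U(\{3\},\{1,2\})}v\|^2\geq\tfrac1{128}\|v\|^2
\end{equation}
for all $v\in\Hi^H$ orthogonal to $\Hi^G$. So a single random gate, alternated with uniformly random linear maps, already has a constant spectral gap. Such an alternation was studied for quantum circuits in \cite{HMH}, with the Clifford group in place of $H$.

It remains to deal with the linear maps. For this we follow Kassabov \cite{K} and view $\SL(3k,\F_2)$ as a quotient of a fixed Kazhdan group. Below, $C_1,C_2,\dots$ are absolute constants.

\begin{lemma}\label{lem:linear}
Let $N\geq11$. In every unitary representation of $G$ we have $\|Q_Hv\|\leq C_1e(v)$ for all $v\in\Hi$, where $e(v)^2=\sum_{j=1}^{N-2}\|Q_jv\|^2$.
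\end{lemma}

\begin{proof}
Write $N=3k+s$ with $0\leq s\leq2$. By \cite[Theorem~1.1]{EJ}, the group $\Lambda=\EL_3(\Z\langle a,b\rangle)$ has property~(T). It is generated by the elementary matrices with off-diagonal entry $1$, $a$ or $b$.

Send $a$ to the nilpotent shift matrix in $M_k(\F_2)$ and $b$ to its transpose. The elements $a^p(1-ab)b^q$ are sent to the matrix units, so $\Lambda$ maps onto $\EL_3(M_k(\F_2))=\SL(3k,\F_2)$. We identify coordinate $m$ of block $i\in\{1,2,3\}$ with the bit $3(m-1)+i$. Then each generator of $\Lambda$ acts as a product $g=g_1\cdots g_l$ of CNOT gates on disjoint pairs of bits at distance at most $5$.

The $g_p$ are commuting involutions. Decomposing $v$ into joint eigenvectors, we find
\[
\|\pi(g)v-v\|^2\leq\sum_p\|\pi(g_p)v-v\|^2 .
\]
If $g_p$ acts on the bits $y<z$, it is a product of at most $9$ swaps and CNOT gates on adjacent bits in $[y,z]$. Each factor lies in some $G_j$ with $j\in[y-1,z]$ and moves $v$ by at most $2\|Q_jv\|$. Every $j$ belongs to at most $7$ of the intervals $[y-1,z]$. Hence $\|\pi(g)v-v\|\leq C_2e(v)$. By property~(T) of $\Lambda$, the vector $v$ is within $C_3e(v)$ of an $\SL(3k,\F_2)$-fixed vector. So each element of $\SL(3k,\F_2)$ moves $v$ by at most $2C_3e(v)$.

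To add the last $s$ bits, consider the groups $R=\langle t_{m+1}(x_j)\mid j\leq m\rangle$ and $C=\langle t_j(x_{m+1})\mid j\leq m\rangle$. Gaussian elimination on the last column gives
\[
\SL(m+1,\F_2)=R\cdot C\cdot\SL(m,\F_2)\cdot R .
\]
Every non-trivial element of $R$ or $C$ is conjugate under $\SL(m,\F_2)$ to a CNOT gate on the bits $m,m+1$. So every element of $\SL(m+1,\F_2)$ is a product of at most $10$ such gates and elements of $\SL(m,\F_2)$. Using this at most twice, we get $\|\pi(h)v-v\|\leq C_1e(v)$ for all $h\in H$. Averaging over $H$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:circuits}
There is $c>0$ such that $\sum_{j=1}^{N-2}Q_j\geq c$ for all $N\geq4$ and every unitary representation of $\Alt(\{0,1\}^N)$ without non-zero invariant vectors.
\end{theorem}

\begin{proof}
The groups $G_j$ contain the swaps of adjacent bits, so they generate the finite group $G$. This settles the finitely many $N\leq10$. For $N\geq11$, Equation~\ref{eqn:one-gate} and Lemma~\ref{lem:linear} give
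\[
\|P_Hv\|\leq\sqrt{128}\,\|Q_1P_Hv\|\leq\sqrt{128}\,\big(\|Q_1v\|+\|Q_Hv\|\big)\leq\sqrt{128}\,(1+C_1)\,e(v).
\]
Therefore $\|v\|\leq\|P_Hv\|+\|Q_Hv\|\leq C_4e(v)$, and $e(v)^2=\langle\sum_jQ_jv,v\rangle$.
\end{proof}

In a \emph{brickwork round}, independent uniform gates are applied on all triples $j,j+1,j+2$, first for $j\equiv1$, then for $j\equiv2$ and then for $j\equiv0$ modulo $3$.

\begin{corollary}\label{cor:walks}
Let $N\geq4$.
\begin{enumerate}
\item Consider the walk on $G$ that applies a uniform gate to a uniformly chosen set of three bits, or to a uniformly chosen set of three consecutive bits. In both cases the spectral gap is $\Theta(1/N)$.
\item The averaging operator of one brickwork round has norm at most $(1+c/16)^{-1/2}$ on the functions on $G$ with mean zero.
\item Let $t\leq2^N-2$ and $0<\theta<1$. After $O\big(N(Nt+\log\frac1\theta)\big)$ steps of either walk, or $O(Nt+\log\frac1\theta)$ brickwork rounds, the image of any $t$-tuple of distinct strings is uniformly distributed on such tuples, up to a factor $1\pm\theta$.
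\end{enumerate}
\end{corollary}

\begin{proof}
\textbf{1)} For consecutive bits the Markov operator is $1-\frac1{N-2}\sum_jQ_j$. It is positive, and by Theorem~\ref{thm:circuits} its gap is at least $c/(N-2)$. The operator for arbitrary triples is the average of this one over all orderings of the bits, so it obeys the same bound. In the other direction, the function $(-1)^{x_1}$ on $\{0,1\}^N$ has mean zero and is fixed by all gates that avoid the first bit. So both gaps are at most $3/N$.

\textbf{2)} We use the detectability lemma \cite{AAV}. It states that if each of finitely many projections $Q_j$ commutes with all but $g$ of the others, and $\sum_jQ_j\geq c$ on the orthogonal complement of their common kernel, then the product of the $1-Q_j$, in any order, has norm at most $(1+c/g^2)^{-1/2}$ on that complement. Here $g=4$.

\textbf{3)} The group $G$ is transitive on the $M\leq2^{Nt}$ tuples of distinct strings. If the averaging operator has norm at most $\lambda$ on the functions with mean zero, then all $m$-step transition probabilities are within $\lambda^m$ of $1/M$. It suffices to choose $m$ with $\lambda^m\leq\theta\,2^{-Nt}$.
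\end{proof}

\end{document}
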